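\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\bA}{\mathbf A}
\newcommand{\bG}{\mathbf G}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

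\begin{document}

\title[Saturating the logarithmic bounds]{Twisted eigenfunctions which saturate the logarithmic bounds on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M=\Gamma\backslash\HH$ be a compact hyperbolic surface and let $e_\lambda$ be an $L^2$-normalized Laplace eigenfunction of frequency $\lambda$, possibly twisted by a unitary representation of $\Gamma$. The arguments of B\'erard, of Sogge, Xi, and Zhang, and of Wyman show that $e_\lambda$ is $O((\lambda/\log\lambda)^{1/2})$ pointwise and that its integrals along a geodesic are $O((\log\lambda)^{-1/2})$, uniformly in the representation. We prove that both bounds are optimal. On every $M$ and at every large $\lambda$, each is attained by an \emph{exact} eigenfunction twisted by a representation of dimension at most $\lambda^C$. We also obtain exact eigenfunctions which place a fixed share of their mass on any given closed geodesic. Hence the conjectures of Reznikov, of Iwaniec and Sarnak, and of Rudnick and Sarnak become false when they are made uniform in the representation.
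\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $M=\Gamma\backslash\HH$ be a closed, connected, oriented hyperbolic surface, and suppose
\begin{equation}\label{eigen}
 -\Delta e_\lambda=(\lambda^2+\tfrac14)e_\lambda\qquad\text{and}\qquad\int_M|e_\lambda|^2=1.
\end{equation}
Local arguments bound $e_\lambda$ pointwise by $O(\lambda^{1/2})$, and its integrals over curves by $O(1)$ \cite{Zel}. Negative curvature gains half a power of the logarithm in both. B\'erard \cite{Ber} proved
\begin{equation}\label{berard}
 \|e_\lambda\|_{L^\infty}=O\big(\lambda^{1/2}(\log\lambda)^{-1/2}\big).
\end{equation}
Sharpening a result of Chen and Sogge \cite{CS}, Sogge, Xi, and Zhang \cite{SXZ} proved
\begin{equation}\label{sxz}
 \int b(s)e_\lambda(\gamma(s))\,ds=O\big((\log\lambda)^{-1/2}\big)
\end{equation}
for geodesics $\gamma$ and $b\in C_0^\infty(\R)$. Wyman \cite{Wym} extended \eqref{sxz} to curves in nonpositively curved surfaces whose curvature avoids that of horocycles. Canzani and Galkowski \cite{CG} obtained it for all curves in surfaces with Anosov geodesic flow. Much more is expected.

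\begin{conjecture}[Reznikov \cite{Rez}]
The integral of $e_\lambda$ over a closed geodesic or a geodesic circle is $O(\lambda^{-1/2+\epsilon})$ for each $\epsilon>0$.
\end{conjecture}

\noindent In the same spirit, Iwaniec and Sarnak \cite{IS} conjectured $\|e_\lambda\|_{L^\infty}=O(\lambda^\epsilon)$, and the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that $|e_\lambda|^2$ equidistributes. Yet apart from Hecke eigenfunctions on arithmetic surfaces, we know of no improvement to \eqref{berard} or \eqref{sxz} on any hyperbolic surface.

The proofs follow waves for a time $c\log\lambda$, so they apply equally to quasimodes of spectral width $1/\log\lambda$. For such quasimodes the logarithmic bounds are sharp (see \cite{HS,Zha}), and Brooks \cite{Bro} and Eswarathasan and Nonnenmacher \cite{EN} showed that they can scar on closed geodesics. But a window of this width holds about $\lambda/\log\lambda$ eigenvalues, and these results say nothing about a single eigenfunction. Exact eigenfunctions with such behavior are known in two discrete models. One is the quantum cat map, by work of Faure, Nonnenmacher, and De Bi\`evre \cite{FND} and of Kim and Koirala \cite{KK}. The other is regular graphs of large girth, by work of Alon, Ganguly, and Srivastava \cite{GS,AGS}.

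We construct exact eigenfunctions of this kind on every hyperbolic surface, in Selberg's setting of automorphic forms with a unitary multiplier. Earlier high-frequency results in this setting point towards delocalization. Quantum ergodicity holds for families of flat bundles with dense holonomy (see \cite{CL}), and Ma \cite{Ma} proved uniform quantum unique ergodicity for an arithmetic family. Fu, Gong, and Wang \cite{FGW} showed that the lower bound of Dyatlov and Jin \cite{DJ} on the mass in open sets is uniform over all unitary representations.

\subsection{Statement of results}

\begin{definition}
Let $\rho$ be a unitary representation of $\Gamma$ on a finite-dimensional Hilbert space $V$. A \emph{$\rho$-eigenfunction of frequency $\lambda$} is a function $u:\HH\to V$ with
\[
 -\Delta u=(\lambda^2+\tfrac14)u\qquad\text{and}\qquad u(\alpha z)=\rho(\alpha)u(z)\quad\text{for }\alpha\in\Gamma.
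\]
The norm $|u|$ is a function on $M$, and $u$ is \emph{normalized} if $\int_M|u|^2=1$.
\end{definition}

These are the eigensections of flat unitary bundles over $M$. The twist changes neither the local equation nor the geodesic flow. It also does not affect the proofs of \eqref{berard} and \eqref{sxz} in \cite{Ber,SXZ,Wym}, where $\gamma$ is now lifted to $\HH$. Indeed, an approximate spectral projector has a kernel $\sum_\alpha k(z,\alpha z')\rho(\alpha)$ with $k$ independent of $\rho$, and these papers bound the contribution of each $\alpha$ in absolute value. So their estimates hold with constants independent of $\rho$.

Fix $o\in\HH$, let $P(z,\theta)$ be the Poisson kernel based at $o$, and set
\[
 \cP f(z)=c_\lambda\int_0^{2\pi}P(z,\theta)^{1/2+i\lambda}f(\theta)\,\frac{d\theta}{2\pi},\qquad c_\lambda^2=\frac{\lambda\tanh\pi\lambda}{2\pi}.
\]
Write $\|f\|$ for the norm in $L^2(d\theta/2\pi)$. Our main theorem says that the eigenfunction $\cP f$ on $\HH$ can be completed to a twisted eigenfunction on $M$ at the cost of one logarithm in mass.

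\begin{theorem}\label{main}
There is a constant $C$ depending only on $M$ with the following property. Let $\Omega\subset\HH$ be a ball, let $\lambda$ be large depending on $\Omega$, and let $f$ be a trigonometric polynomial of degree at most $\lambda^3$ with $\|f\|=1$. Then there exist a unitary representation $\rho$ of dimension at most $\lambda^C$ and a $\rho$-eigenfunction $u$ of frequency $\lambda$ such that
\[
 \int_M|u|^2\le C\log\lambda
\]
and, for every complex measure $\mu$ on $\Omega$ with total variation $\|\mu\|$,
\begin{equation}\label{domination}
 \Big|\int u\,d\mu\Big|^2\ge\sum_{\substack{\alpha\in\Gamma\\ d(o,\alpha o)\le\log\lambda}}\Big|\int\cP f(\alpha z)\,d\mu(z)\Big|^2-\lambda^{-1}\|\mu\|^2.
\end{equation}
\end{theorem}

In the next statements, a \emph{twisted eigenfunction} $e_\lambda$ is a normalized $\rho$-eigenfunction of frequency $\lambda$ for some $\rho$ of dimension at most $\lambda^C$. The constant $c>0$ depends only on $M$.

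\begin{theorem}\label{periods}
Let $\gamma$ be a unit-speed geodesic in $M$ with a lift $\tilde\gamma$, and let $b$ be bounded, measurable and compactly supported. For every sufficiently large $\lambda$, there is a twisted eigenfunction with
\begin{equation}\label{period lower}
 \Big|\int b(s)e_\lambda(\tilde\gamma(s))\,ds\Big|\ge c\,\|b\|_{L^2}(\log\lambda)^{-1/2}.
\end{equation}
If $\gamma$ is any unit-speed curve and $b\ge0$, the same holds for an unbounded set of $\lambda$.
\end{theorem}

B\'erard's bound is attained too, and quantum unique ergodicity fails.

\begin{corollary}\label{sup}
Let $x\in M$. For every sufficiently large $\lambda$, there is a twisted eigenfunction with $|e_\lambda(x)|\ge c\,\lambda^{1/2}(\log\lambda)^{-1/2}$.
\end{corollary}

\begin{corollary}\label{scar}
Let $\gamma$ be a closed geodesic and $\delta_\gamma$ its normalized arc length measure. For every sufficiently large $\lambda$, there is a twisted eigenfunction with
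\[
 \int_{d(z,\gamma)\le\lambda^{-1/4}}|e_\lambda|^2\ge c.
\]
These can be chosen so that every weak limit of the measures $|e_\lambda|^2\,dz$ is at least $c\,\delta_\gamma$.
\end{corollary}

There is also a consequence for scalar functions: on finite covers, narrowing the spectral window gains nothing.

\begin{corollary}\label{covers}
Let $\gamma$ be a geodesic, $b$ as in Theorem \ref{periods}, and $\lambda$ sufficiently large. For every $\epsilon>0$ there are a finite cover $M'$ of $M$ and a unit vector $w\in L^2(M')$, spanned by eigenfunctions with eigenvalues within $\epsilon$ of $\lambda^2+\frac14$, such that
\[
 \sum_{\gamma'}\Big|\int b(s)w(\gamma'(s))\,ds\Big|^2\ge c\,\|b\|_{L^2}^2(\log\lambda)^{-1}.
\]
The sum is over the lifts $\gamma'$ of $\gamma$ to $M'$.
\end{corollary}

The representation depends on $\lambda$, so these results do not decide the three conjectures for the untwisted Laplacian on a fixed surface. They do show that no argument which is uniform in the twist can gain anything over \eqref{berard} or \eqref{sxz}, however long the times it handles and even if it uses the eigenvalue equation exactly.

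To prove Theorem \ref{main}, we cut $M$ along a closed geodesic. A vector-valued solution on the cut surface can be glued by a unitary map precisely when its Cauchy data on the two sides have the same Gram matrix. This is the uniqueness of purifications familiar from quantum information, and the regluing is a bending deformation in the sense of \cite{JM}. We follow $\cP f$ across $C\log\lambda$ lifts of the cut and store each part of it in a separate coordinate. By then the Gram matrix has nearly forgotten $f$, and the discrepancy between the two sides is nearly cancelled by a fixed isotropic solution of mass $O(\log\lambda)$. Brouwer's theorem makes the cancellation exact. The idea of closing up a spreading wave after a logarithmic time is also behind \cite{FND} and \cite{GS}, where the closing is done by a short quantum period and by gluing two trees.

\subsection{Examples}

\begin{example}[Direct sums]
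A large dimension is of no help by itself. Both $|\int u\,d\mu|^2$ and $\int_M|u|^2$ are additive over orthogonal summands of $\rho$, so their ratio is at most the largest ratio of a summand. In particular, many copies of the trivial representation do no better than one, and $\rho$ may be taken irreducible in Theorem \ref{periods} and Corollary \ref{sup}.
\end{example}

\begin{example}[Circles]
The mean of $e_\lambda$ over the circle of radius $r$ about $x\in\HH$ is $P_{-1/2+i\lambda}(\cosh r)\,e_\lambda(x)$, where the Legendre function satisfies
\[
 P_{-1/2+i\lambda}(\cosh r)=\Big(\frac{2}{\pi\lambda\sinh r}\Big)^{1/2}\cos(\lambda r-\pi/4)+O(\lambda^{-3/2}).
\]
So Corollary \ref{sup} saturates \eqref{sxz} for circles whenever the cosine stays away from zero. At the zeros of the Legendre function the integral vanishes for every $\rho$. This is why Theorem \ref{periods} cannot hold for all large $\lambda$ when $\gamma$ is a general curve.
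\end{example}

\section{Reduction and lift to the universal cover}

We first deduce the other results from Theorem \ref{main}, and then reduce that theorem to two propositions. A \emph{wave} is a solution of $(\Delta+\lambda^2+\frac14)v=0$ with values in a Hilbert space. The constants $C,c>0$ depend only on $M$ and may change from line to line, and $\lambda$ is always large. We refer to \cite{Hel,Iwa} for harmonic analysis on $\HH$.

The kernel of $\cP\cP^*$ is
\[
 E(z,z')=c_\lambda^2\,P_{-1/2+i\lambda}(\cosh d(z,z'))=O(\lambda e^{-d(z,z')/2}),
\]
which is the density of the spectral measure of $\sqrt{-\Delta-1/4}$ at $\lambda$. In the upper half-plane, use the Fermi coordinates $z=e^t(\tanh r+i\sech r)$ about the imaginary axis. Separation of variables gives waves
\[
 \Phi_{k,j}=(\cosh r)^{-1/2}\psi_{k,j}(r)e^{ikt},\qquad k\in\R,\quad j\in\{0,1\},
\]
where $\psi_{k,0}$ and $\psi_{k,1}$ are real even and odd solutions of
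\begin{equation}\label{psi ode}
 \psi''+\big(\lambda^2-(k^2+\tfrac14)\sech^2r\big)\psi=0,
\end{equation}
normalized to be asymptotic to a cosine of amplitude $1$ as $r\to\infty$. The eigenfunction expansion for \eqref{psi ode} reads
\begin{equation}\label{E modes}
 E(z,z')=\frac1{2\pi^2}\sum_j\int_\R\Phi_{k,j}(z)\overline{\Phi_{k,j}(z')}\,dk.
\end{equation}

\begin{proof}[Proof of Theorem \ref{periods} and Corollary \ref{sup}]
Fix a compactly supported measure $\mu$ and put $\mathcal E(\lambda)=\iint E\,d\mu\,d\bar\mu$. The functional $f\mapsto\int\cP f\,d\mu$ has squared norm $\mathcal E(\lambda)$, and it is represented by a function with derivative $O(\lambda^{3/2})$. Restricting it to degree at most $\lambda^3$ therefore lowers its squared norm by $O(\lambda^{-3})$. Keeping only the identity term in \eqref{domination} and normalizing, we obtain
\[
 \Big|\int e_\lambda\,d\mu\Big|^2\ge\frac{\mathcal E(\lambda)-O(\lambda^{-1})}{C\log\lambda}.
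\]
For a point mass, $\mathcal E(\lambda)=c_\lambda^2$, which gives Corollary \ref{sup}. For $\mu=b\,ds$ on the imaginary axis, \eqref{E modes} gives $\mathcal E(\lambda)=(2\pi^2)^{-1}\int|\hat b(k)|^2\psi_{k,0}(0)^2\,dk$. By \eqref{psi ode}, $\psi_{k,0}(0)^2\to1$ as $\lambda\to\infty$ for each $k$. Hence $\liminf\mathcal E(\lambda)\ge\|b\|_{L^2}^2/\pi$ by Fatou's lemma.

For a general curve and $b\ge0$, we use that the heat kernel $p_t$ decreases with distance. As $t\to0$,
\[
 \int_0^\infty e^{-t(\lambda^2+1/4)}\mathcal E(\lambda)\,d\lambda\ge\iint p_t(|s-s'|)b(s)b(s')\,ds\,ds'\sim(4\pi t)^{-1/2}\|b\|_{L^2}^2,
\]
and so $\limsup\mathcal E(\lambda)\ge\|b\|_{L^2}^2/\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scar}]
Let the imaginary axis be a lift of $\gamma$. With $\omega(\xi)=\Im o/|o-\xi|^2$ and $g=\omega^{1/2-i\lambda}f$, we have $\|f\|^2=\pi^{-1}\int_\R|g|^2$ and
\[
 \cP f(z)=\frac{c_\lambda}\pi\int_\R\Big(\frac y{|z-\xi|^2}\Big)^{1/2+i\lambda}g(\xi)\,d\xi,\qquad z=x+iy.
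\]
Take $g=\lambda^{1/4}\chi(\lambda^{1/2}\xi)$, where $\chi\ge0$ is smooth, supported in $[-\frac14,\frac14]$, and scaled so that $\|f\|=1$. On the set
\[
 U=\{1\le y\le\lambda^{1/4},\ |x|\le y^2\lambda^{-1/2}\}
\]
the phase of the integrand stays within $1$ of its value at $\xi=0$, so $|\cP f|^2\ge c\lambda^{1/2}/y$. Since $\|f'\|=O(\lambda)$, this survives truncating $f$ at degree $\lambda^3$ and renormalizing. The set $U$ is within $\lambda^{-1/4}$ of the axis and within $\frac12\log\lambda$ of $o$. Integrating $|\cP f|^2y^{-2}\,dx\,dy$ across $U$ gives at least $c\,dy/y$, along a segment of length $\frac14\log\lambda$. Now take $\Omega$ to contain a fundamental domain, apply \eqref{domination} to point masses, integrate, and divide by $C\log\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{covers}]
For any unitary $\rho$ let $I_\rho u=\int b(s)u(\tilde\gamma(s))\,ds$. By Sobolev embedding, $I_\rho(1-\Delta)^{-1}$ is bounded on $L^2$ uniformly in $\rho$. For $\chi\in C_0([0,\infty))$, consider $I_\rho\chi(-\Delta)(1-\Delta)^{-2}I_\rho^*$. If $\chi(x)=(1+x)^2e^{-tx}$, this operator is $\rho(j)$ for some $j\in\ell^1(\Gamma)$ independent of $\rho$. Such $\chi$ span a dense subspace, so for every $\chi$ the same is true with $j$ in the full group $C^*$-algebra.

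Take $\chi=(1+x)^2\chi_0$, where $0\le\chi_0\le1$ equals $1$ at $\lambda^2+\frac14$ and is supported within $\epsilon$ of it. By Theorem \ref{periods}, $\|j\|\ge c\|b\|_{L^2}^2/\log\lambda$. Lubotzky and Shalom \cite{LS} proved that representations with finite image are dense in the unitary dual of a surface group. Hence $\|\rho(j)\|\ge\|j\|/2$ for the regular representation $\rho$ of some finite quotient. Sections for this $\rho$ are functions on the corresponding cover, and the corollary follows.
\end{proof}

We turn to Theorem \ref{main}. Given a nonseparating simple closed geodesic $\gamma_0$, we call its lifts to $\HH$ \emph{walls}. The closures of the complementary components are \emph{pieces}. The group $\Gamma$ is transitive on walls and on pieces, and distinct walls are at least some $d_0>0$ apart. Let $\Gamma_Y$ be the stabilizer of the piece $Y$.

Choose coordinates in which the imaginary axis $a_0$ is a wall, with stabilizer generated by $\tau z=e^\ell z$. Let $Y_\pm$ be the piece adjoining $a_0$ on the side $\pm r>0$. Every piece has walls of both coorientations, so we may assume $o\in Y_+$. Let $B_n$ be the union of the pieces separated from $Y_+$ by at most $n$ walls. It is convex.

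\begin{lemma}\label{thin}
We may choose $\gamma_0$ so that, for every $1$-separated set $\mathcal N\subset B_n$ and every $z\in\HH$,
\[
 \sum_{x\in\mathcal N}e^{-d(z,x)/4}\le C^{n+1}.
\]
\end{lemma}

\begin{proof}
A convex set of area at most $|M|$ and diameter at most $d$, where $d\ge1$, is covered by $C_0d$ unit balls centered in the set, with $C_0$ depending only on $|M|$. To see this, take circles of integer radius about one of its points, and $1$-separated points of the set on one such circle. Consecutive points span disjoint triangles with the center, and all but a bounded number of these have area at least $c$. So each circle carries a bounded number of points.

Fix $R_0$ with $C_0(2R_0+2)\le e^{R_0/5}$. Let $\gamma_0$ cross every simple closed geodesic of length at most $2R_0+2$. The image of a nonseparating curve under a high power of a pseudo-Anosov map will do \cite[Chapter 14]{FM}. The shortest closed geodesic in $\Gamma_Y\backslash Y$ is simple, so it is longer than $2R_0+2$. Hence for $x\in Y$, the convex set $Y\cap B(x,R_0+1)$ embeds in $\Gamma_Y\backslash Y$ and is covered by $e^{R_0/5}$ unit balls. By convexity and induction, $Y\cap B(x,mR_0)$ is covered by $e^{mR_0/5}$ unit balls centered in $Y$.

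Nearest point projection lets us assume $z\in B_n$, and the case $n=0$ follows. In general, the segment from $z$ to $x$ passes through at most $2n+1$ pieces. Record, to within distance $1$, where it leaves each piece. Each record leaves boundedly many choices for the next piece, so we may apply the case $n=0$ at most $2n+1$ times in succession.
\end{proof}

We fix this $\gamma_0$. The same bound then holds for integrals over $B_n$, and for sums over the walls in $B_n$ or over the points of a $\Gamma$-orbit in $B_n$. The critical exponent of $\Gamma_Y$ is at most $1/4$. So its limit set has measure zero, and $-\Delta\ge1/4$ on the quotient of $\HH$ by any of its subgroups \cite{Sul}.

\begin{lemma}\label{quotient}
For each $R\ge1$ there is a normal subgroup $\Gamma'\subset\Gamma$ of index at most $e^{CR}$ with these properties. The order $L$ of $\tau$ in $Q=\Gamma/\Gamma'$ satisfies $R\le L\le CR$. If $a,a'$ are walls within distance $2R$ of $a_0$ and $a'\in\Gamma'a$, then $a'\in\langle\tau^L\rangle a$.
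\end{lemma}

\begin{proof}
As in Takeuchi \cite{Tak}, we first deform $\Gamma$ into $PGL_2(\mathbb Q)$. Write the surface relation as $\beta_0\tau\beta_0^{-1}=\tau w$, where $\tau=\operatorname{diag}(x,1)$ and $w\in SL_2(\R)$ is, up to sign, a product of commutators of the other generators. Taking traces gives $xw_{11}+w_{22}=x+1$, and $w_{11}\ne1$ because $w$ is hyperbolic. Perturb the other generators to be rational, solve for $x$, and then solve for a nearby rational $\beta_0$. A small deformation is still discrete and faithful \cite{Wei}. In particular, the elements outside $\langle\tau\rangle$ have four nonzero entries.

Write $x=x_1/x_2$ in lowest terms, with $x_1>x_2\ge1$. Represent the generators by integer matrices, with $\tau=\operatorname{diag}(x_1,x_2)$, and let $N$ be the product of their determinants. Take a prime $L>N$ in $[C'R,2C'R]$, with $C'$ large, and put
\[
 q=(x_1^L-x_2^L)/(x_1-x_2)\ge x_1^{L-1}.
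\]
Each prime factor of $q$ is $L$ or is $1$ modulo $L$, so $q$ is prime to $N$. Let $\Gamma'$ be the kernel of projective reduction modulo $q$. Then $\tau$ has order $L$ and $|Q|\le q^4$.

Walls within $2R$ of $a_0$ have the form $a=\tau^m\beta a_0$ and $a'=\tau^{m'}\beta'a_0$, where $\beta,\beta'$ have word length $O(R)$ and hence integer entries of size at most $e^{CR}$. Suppose $a'\in\Gamma'a$. Then $\beta'=\tau^i\beta\tau^j$ in $Q$, with $|i|,|j|\le L/2$ and $i\equiv m-m'$ modulo $L$. The entries are smaller than $q$, so if one of $\beta,\beta'$ is diagonal then both are, and $a=a'=a_0$. Otherwise, comparing entries in each column and each row gives
\[
 \beta'_{1s}\beta_{2s}\equiv x^i\beta_{1s}\beta'_{2s}\quad\text{and}\quad\beta'_{s1}\beta_{s2}\equiv x^j\beta_{s1}\beta'_{s2}\pmod q,\qquad s=1,2.
\]
After clearing denominators, all terms have size at most $e^{2CR}x_1^{L/2}<q/2$. So these are equalities, $\beta'=\tau^i\beta\tau^j$ holds in $\Gamma$, and $a'=\tau^{m'+i-m}a$.
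\end{proof}

From now on $R$ is a constant multiple of $\log\lambda$, to be fixed in Section \ref{last}. We write $\Gamma'_Y=\Gamma_Y\cap\Gamma'$, abbreviate $\Gamma_{Y_\pm}$ and $\Gamma'_{Y_\pm}$ to $\Gamma_\pm$ and $\Gamma'_\pm$, and set
\[
 Z=\{|r|\le3\log\lambda\}.
\]
This strip contains $\Omega$ and a fixed fundamental domain $\mathcal F$ for $\Gamma_+$ in $Y_+$.

\begin{definition}
Let $\rho$ be a unitary representation of $Q$ on a Hilbert space $V$. A \emph{piecewise wave} is a family of waves $u_Y:\HH\to V$, one for each piece, with
\begin{equation}\label{equivariance}
 u_{\alpha Y}(\alpha z)=\rho(\alpha)u_Y(z)\qquad\text{for }\alpha\in\Gamma.
\end{equation}
We write $u^\pm=u_{Y_\pm}$.
\end{definition}

Restricting each $u_Y$ to $Y$ gives a section of a flat bundle over $M$ with a jump along $\gamma_0$. To measure the jump, expand a wave $v$ with $v\circ\tau=\rho(\tau)v$, defined on at least one side of $a_0$, as
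\[
 v=\sum_\nu v_\nu\Phi_\nu,\qquad\nu=(k,j)\in\tfrac{2\pi}{L\ell}\Z\times\{0,1\}.
\]
Then $\rho(\tau)v_\nu=e^{ik\ell}v_\nu$, and we call $e^{ik\ell}$ the \emph{multiplier} of $\nu$. We say $\nu$ is \emph{low} if $|k|\le\lambda^2$ and \emph{high} otherwise. The set $\cJ$ of low indices has at most $\lambda^3$ elements. Let $\bA v:\C^\cJ\to V$ be the map whose columns are the low coefficients $v_\nu$, and let $\bG v=(\langle v_\nu,v_{\nu'}\rangle)_{\nu,\nu'\in\cJ}$ be their Gram matrix.

The entries of $\bG v$ vanish unless $\nu$ and $\nu'$ have the same multiplier. The \emph{flux} of a Hermitian matrix $D$ with this block form is
\begin{equation}\label{flux}
 \Im\int_0^\ell\sum_{\nu,\nu'}D_{\nu\nu'}\,\partial_r\Phi_\nu\,\overline{\Phi_{\nu'}}\,\cosh r\,dt.
\end{equation}
It does not depend on $r$, and only terms with $k=k'$ contribute. Let $\cD$ be the real vector space of such matrices with flux zero.

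The first proposition removes the jump in the high modes at negligible cost. The second lets us prescribe the discrepancy in the low modes, up to a small error.

\begin{proposition}\label{high}
Let $V$ be finite-dimensional, let $u$ be a piecewise wave with $|u^\pm|\le\lambda^C$ on $Z$, and let $W$ be a unitary map of $V$ commuting with $\rho(\tau)$. Then there are functions $v_Y\in C^1(Y;V)$, which are waves in the interior of $Y$ and satisfy \eqref{equivariance}, such that
\[
 (u^++v^+)_\nu=W(u^-+v^-)_\nu\quad\text{for all high }\nu,\qquad \sup|v_Y|+\|\bA v^\pm\|\le e^{-\lambda}.
\]
The maps $\bA v^\pm$ are linear in $u$ and continuous in $W$.
\end{proposition}

\begin{proposition}\label{low}
Let $f$ and $\Omega$ be as in Theorem \ref{main}. There are $\epsilon=\lambda^{-C_1}$, a choice of $R$, and a representation of $Q$ of dimension at most $\lambda^C$ for which the following holds. To each $D\in\cD$ with $\|D\|\le\epsilon$ we can assign a piecewise wave $u_D$, varying continuously in a finite-dimensional space, so that
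\begin{enumerate}
\item $\|\bG u_D^+-\bG u_D^--D\|\le\epsilon/2$,
\item $\bG u_D^\pm\ge\lambda^{-2}$,
\item $|u_D^\pm|\le\lambda^C$ on $Z$ and $\int_{\mathcal F}|u_D^+|^2\le C\log\lambda$,
\item $u_D^+$ satisfies \eqref{domination} with $\lambda^{-2}$ in place of $\lambda^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal K$ be the set of triples $(D,X^+,X^-)$ of the following kind. The matrix $D\in\cD$ has $\|D\|\le\epsilon$. The maps $X^\pm:\C^\cJ\to V$ have norm at most $e^{-\lambda}$, and their $\nu$th columns lie in the eigenspace of $\rho(\tau)$ for the multiplier of $\nu$. This is a compact convex subset of a finite-dimensional space.

By (2), the maps $\bA u_D^\pm+X^\pm$ are injective. So the isometric factors $\omega^\pm$ in their polar decompositions are continuous on $\mathcal K$. The unitary maps $W$ which commute with $\rho(\tau)$ and satisfy $W\omega^-=\omega^+$ form a fiber bundle over $\mathcal K$, because in each eigenspace the unitary group fibers over the Stiefel manifold. As $\mathcal K$ is contractible, we may choose $W$ continuously.

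Let $v$ be given by Proposition \ref{high} for $u_D$ and $W$, put $w=u_D+v$, and define
\[
 \Psi(D,X^+,X^-)=\big(D-\bG w^++\bG w^-,\ \bA v^+,\ \bA v^-\big).
\]
Green's formula on $\Gamma_+\backslash Y_+$ shows that $\Im\int_0^\ell\langle\partial_rw^\pm,w^\pm\rangle\,dt$, taken at $r=0$, is the same for both signs. The high modes contribute equally to the two, since they differ by $W$. Hence $\bG w^+-\bG w^-$ has flux zero. By (1), (3), and part (2) of Lemma \ref{modes} below, the first entry of $\Psi$ has norm at most $\epsilon/2+\lambda^Ce^{-\lambda}\le\epsilon$. So $\Psi$ maps $\mathcal K$ continuously to itself, and it has a fixed point by Brouwer's theorem.

At the fixed point, $\bG w^+=\bG w^-$ and $\bA w^\pm=\bA u_D^\pm+X^\pm$. Therefore $\bA w^+=W\bA w^-$. Now $w^+_\nu=Ww^-_\nu$ for all $\nu$, so $w^+$ and $Ww^-$ have the same Cauchy data on $a_0$. Since $W$ commutes with $\rho(\tau)$, we may cut the flat bundle of $\rho$ along $\gamma_0$ and reglue it by $W$. The result is a flat unitary bundle of the same rank, whose holonomy agrees with $\rho$ on $\Gamma_+$. In this bundle $w$ is a $C^1$ weak solution of the eigenvalue equation, hence an eigensection.

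Let $u$ be its lift to $\HH$, equal to $w^+$ on $Y_+$. By (3), $\int_M|u|^2\le C\log\lambda$ and $|u|\le\lambda^C$ everywhere. Since $\bA(u-u_D^+)=\bA v^+$, part (5) of Lemma \ref{modes} gives $|u-u_D^+|\le e^{-\lambda/2}$ on $\Omega$. Now \eqref{domination} follows from (4).
\end{proof}

\section{Mode bounds and proof of Proposition \ref{high}}

Define $\vartheta\in(-\pi/2,\pi/2)$ by $\sin\vartheta=\tanh r$, so that $\Delta=\cos^2\vartheta\,(\partial_\vartheta^2+\partial_t^2)$. If $v=\sum_k\hat v_k(\vartheta)e^{ikt}$ is a $\tau^L$-invariant wave, then
\begin{equation}\label{theta ode}
 \hat v_k''=q_k\hat v_k,\qquad q_k=k^2-(\lambda^2+\tfrac14)\cosh^2r.
\end{equation}
The point of the next lemma is that the exponents in (3) and (4) match at $|k|=\lambda^2$.

\begin{lemma}\label{modes}
Let $v$ be a $\tau^L$-invariant wave and let $\nu$ be low.
\begin{enumerate}
\item We have $|\psi_\nu|\le\lambda^2$. For $r\ge2\log\lambda$, we have $\psi_\nu(r)=\cos(\lambda r+\theta_\nu)+O(\lambda^3e^{-2r})$, and this may be differentiated at the cost of a factor $\lambda$.
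\item $|v_\nu|\le\lambda^C\sup_Z|v|$.
\item $|v_\nu|\le e^{\pi\lambda^2/2+C\lambda}\big(|\hat v_k(0)|+|\hat v_k'(0)|\big)$, where $\nu=(k,j)$.
\item Uniformly for $|k|>\lambda^2$ and for $\vartheta$ in a compact subset of $(-\pi/2,\pi/2)$,
\[
 |\hat v_k(\vartheta)|+|\hat v_k'(\vartheta)|\le e^{-(\pi/2-|\vartheta|-o(1))|k|}\sup_Z|v|\qquad\text{as }\lambda\to\infty.
\]
\item If $|v|\le\lambda^C$ on $Z$ and $\|\bA v\|\le e^{-\lambda}$, then $|v|\le e^{-\lambda/2}$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The asymptotics follow from \eqref{psi ode} by variation of parameters. Write \eqref{psi ode} as $\psi''+p\psi=0$, where $p$ is increasing for $r\ge0$. Where $p\ge0$, the quantity $\psi'^2+p\psi^2$ increases to $\lambda^2$. So there $|\psi'|\le\lambda$ and $|\psi|\le C\lambda\log\lambda$. Where $p<0$, the function $|\psi|$ is increasing, since $\psi$ is even or odd.

(2) Integrate $(\cosh r)^{1/2}\hat v_k$ against $\psi_\nu$ over $|r|\le3\log\lambda$. The mode of the other parity drops out, and $\int\psi_\nu^2\ge1$ by (1).

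(3) While $\cosh r\le\lambda/2$ we have $|q_k|\le\lambda^4$. So $(\lambda^4|\hat v_k|^2+|\hat v_k'|^2)^{1/2}$ grows by at most $e^{\lambda^2|\vartheta|}\le e^{\pi\lambda^2/2}$. Over the remaining range the potential in \eqref{psi ode} has integral $O(\lambda^2)$. So for $\psi=(\cosh r)^{1/2}\hat v_k$, the quantity $\lambda^2|\psi|^2+|\psi'|^2$ grows by at most $e^{C\lambda}$. The asymptotics of $\psi$ at $r=\pm\infty$ determine $v_\nu$.

(4) The region $\cosh r\le\lambda^{1/2}$ is an interval $|\vartheta|\le\vartheta_1$ with $\vartheta_1=\pi/2-o(1)$. On it $q_k\ge\kappa^2$, where $\kappa=(1-2/\lambda)^{1/2}|k|$. The maximum principle gives
\[
 |\hat v_k(\vartheta)|\le\frac{\cosh\kappa\vartheta}{\cosh\kappa\vartheta_1}\sup_Z|v|,
\]
and \eqref{theta ode} then bounds the derivative.

(5) Use (1) for the low modes and (4) for the high modes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
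Fix $\vartheta_0>0$ so that $\{|\vartheta|\le\vartheta_0\}$ covers an embedded collar of $\gamma_0$. For $|k|>\lambda^2$, let $\eta_k$ solve \eqref{theta ode} on $[0,\vartheta_0]$ with $\eta_k(0)=1$ and $\eta_k(\vartheta_0)=0$. Here $k^2/4\le q_k\le k^2$, so by comparison
\[
 N_k:=-\eta_k'(0)\asymp|k|\qquad\text{and}\qquad|\eta_k|+|\eta_k'/k|\le Ce^{-|k|\vartheta/2}.
\]
Let $\mathcal H$ be the space of sequences $(b_k)_{|k|>\lambda^2}$ with $\rho(\tau)b_k=e^{ik\ell}b_k$, normed by $\|b\|^2=\sum k^4|b_k|^2$. We record the high Cauchy data of a function $v$ as
\[
 \mathbf Hv=\big(\hat v_k(0),\,N_k^{-1}\hat v_k'(0)\big)_{|k|>\lambda^2}\in\mathcal H\oplus\mathcal H.
\]

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,\vartheta_0/2]$ and $0$ near $\vartheta_0$. Given $b=(b^+,b^-)\in\mathcal H\oplus\mathcal H$, place the function
\[
 \chi(|\vartheta|)\sum_kb_k^\pm\eta_k(|\vartheta|)e^{ikt}
\]
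in the half of the collar lying in $Y_\pm$. Extend it by \eqref{equivariance}, and by zero outside the collars, to a family $v^0_Y\in C^1(Y;V)$. The error $g_Y=(\Delta+\lambda^2+\frac14)v_Y^0$ vanishes near the walls, and $|g_Y|\le e^{-c\lambda^2}\|b\|$.

The Green's function
\[
 \mathcal G(d)=\frac1{2\sqrt2\pi}\int_d^\infty\frac{e^{-i\lambda s}\,ds}{\sqrt{\cosh s-\cosh d}}
\]
has a logarithmic singularity and is $O(e^{-d/2})$ at infinity, uniformly in $\lambda$. By Lemma \ref{thin},
\[
 v_Y^1(z)=\int_Y\mathcal G(d(z,x))g_Y(x)\,dx
\]
is $O(e^{-c\lambda^2}\|b\|)$ on $\HH$. It is a wave in a fixed two-sided neighborhood of each wall of $Y$. So by elliptic regularity, its derivatives of order at most $3$ obey the same bound on these walls, with a smaller $c$. Then $v=v^0+v^1$ is a wave inside each piece. Since $v^0$ has no low modes near $a_0$, part (3) of Lemma \ref{modes} gives
\begin{equation}\label{gain}
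 \|\bA v^\pm\|\le e^{(\pi/2-c)\lambda^2}\|b\|.
\end{equation}

Moreover,
\[
 \mathbf Hv^+-W\mathbf Hv^-=(b^+-Wb^-,\,-b^+-Wb^-)+O(e^{-c\lambda^2}\|b\|).
\]
The main term is $\sqrt2$ times a unitary map of $b$. So there is a unique $b$ for which the left side equals $W\mathbf Hu^--\mathbf Hu^+$, and it is linear in $u$ and continuous in $W$. By part (4) of Lemma \ref{modes}, $\|b\|\le e^{-(\pi/2-o(1))\lambda^2}$. Together with \eqref{gain}, this proves the proposition.
\end{proof}

\section{Waves on distant walls}

In this section we show that a wave forgets its origin after crossing $C\log\lambda$ walls. We begin with plane waves. For a boundary point $\xi=\pm e^s$, set
\[
 y_\xi(z)=\frac{2|\xi|\Im z}{|z-\xi|^2}=\frac1{\cosh r\cosh(t-s)\mp\sinh r}.
\]
This is the height of $z$ in coordinates where $\xi=\infty$ and $a_0$ is the unit semicircle. Let $\cA_n(\xi)$ be the set of walls $a$ on the side of $a_0$ away from $\xi$, with exactly $n$ pieces between $a_0$ and $a$. In the same coordinates, such a wall is a semicircle with some center $m_a(\xi)$ and radius $w_a(\xi)$. If $a=\alpha a_0$, then
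\begin{equation}\label{cocycle}
 y_\xi\circ\alpha=w_a(\xi)\,y_{\alpha^{-1}\xi}.
\end{equation}
The limit set of each piece is null, so the diameters of these semicircles tile $(-1,1)$ up to measure zero. Hence $\sum_{a\in\cA_n(\xi)}w_a=1$. Also $w_a\le e^{-d(a,a_0)}\le e^{-nd_0}$.

Let $\T=(\R\setminus0)/\langle\tau\rangle$, a pair of circles with coordinate $s$, and put $T_a\xi=\alpha^{-1}\xi\in\T$. If $a$ has endpoints $\mp e^{s_1},\mp e^{s_2}$, then its endpoints in the new coordinates are, up to a reflection, $x_i=\tanh((s_i-s)/2)$. They satisfy $\partial_sx_i=(x_i^2-1)/2$. Up to sign and translation, the coordinate of $T_a\xi$ is $\log((e^{s_1}+e^s)/(e^{s_2}+e^s))$. It follows that for $a,a'\in\cA_n(\xi)$,
\begin{equation}\label{derivatives}
 |\partial_sT_a|=w_a,\qquad\partial_s\log w_a=m_a\in(-1,1),\qquad|\partial_s(m_a-m_{a'})|\le|m_a-m_{a'}|.
\end{equation}
For $\beta\in\R$, define an operator $\cL_\beta$ on functions on $\T$ by
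\[
 \cL_\beta^n\phi(\xi)=\sum_{a\in\cA_n(\xi)}w_a(\xi)^{1+i\beta}\phi(T_a\xi).
\]
By \eqref{cocycle}, these are indeed the powers of one operator. The second half of the next lemma is a simple case of Dolgopyat's estimate \cite{Dol}.

\begin{lemma}\label{mixing}
Let $\phi$ be a Lipschitz function on $\T$, with mean $\langle\phi\rangle$ with respect to $ds$. Then
\[
 \|\cL_0^n\phi-\langle\phi\rangle\|_\infty\le Ce^{-cn}\|\phi\|_{\mathrm{Lip}}\qquad\text{and}\qquad\|\cL_{\pm2\lambda}^n\phi\|_\infty\le\lambda e^{-cn}\|\phi\|_{\mathrm{Lip}}.
\]
\end{lemma}

\begin{proof}
By \eqref{derivatives},
\begin{equation}\label{LY}
 |\cL_\beta^n\phi|\le\cL_0^n|\phi|,\qquad|(\cL_\beta^n\phi)'|\le(1+|\beta|)\cL_0^n|\phi|+e^{-nd_0}\|\phi'\|_\infty.
\end{equation}
We have $\cL_01=1$. Almost every boundary point lies beyond exactly one wall, other than $a_0$, of the piece adjoining $a_0$ on its side. So the branches $T_a$ with $n=1$ cover almost every point of $\T$ once. Since $|\partial_sT_a|=w_a$, the operator $\cL_0$ preserves means.

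By \eqref{LY} and the theorem of Ionescu Tulcea and Marinescu \cite{ITM}, $\cL_0$ is quasicompact and has bounded powers on Lipschitz functions. For the first estimate it remains to show that an eigenfunction $\phi$ with a unimodular eigenvalue is constant. If $|\phi|$ is largest at $\xi$, then $\phi$ takes a single value on $\{T_a\xi:a\in\cA_n(\xi)\}$, so we need only see that these sets become dense. Given an arc $I$ and large $n$, some wall $n-1$ pieces away from $a_0$ has both endpoints in $I$. The piece beyond it has further walls of both coorientations. For one of them, $\alpha^{-1}a_0$ say, the point $\alpha^{-1}\xi$ lies beyond that wall. Then $a=\alpha a_0$ belongs to $\cA_n(\xi)$ and $T_a\xi\in I$.

Now let $\beta=\pm2\lambda$ and use the norm $\|\phi\|_*=\|\phi\|_\infty+\lambda^{-1}\|\phi'\|_\infty$. The powers of $\cL_\beta$ are uniformly bounded in this norm by \eqref{LY}. Suppose $\|\phi\|_*\le1$, and put $n_1=\lceil d_0^{-1}\log\lambda\rceil$ and $\phi_1=\cL_\beta^{n_1}\phi$. The integral of $|\phi_1|^2$ over either circle is
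\[
 \sum_{a,a'}\int_0^\ell e^{i\beta\log(w_a/w_{a'})}\,w_aw_{a'}\,\phi(T_a\xi)\overline{\phi(T_{a'}\xi)}\,ds.
\]
By \eqref{derivatives}, the quantities $w_a$ and $|m_a-m_{a'}|$ vary by bounded factors on $[0,\ell]$. Since $w_a\le\lambda^{-1}$, the amplitude and its derivative are $O(w_aw_{a'})$. The semicircles have disjoint diameters, so the pairs with $|m_a-m_{a'}|\le\lambda^{-1/2}$ at $s=0$ contribute $O(\lambda^{-1/2})$. For the other pairs the phase has derivative $\beta(m_a-m_{a'})$, and one integration by parts gains a factor $O(\lambda^{-1/2})$. Thus $\langle|\phi_1|\rangle\le C\lambda^{-1/4}$.

By the first estimate, $\cL_0^{n_2}|\phi_1|\le C\lambda^{-1/4}$ for some $n_2=O(\log\lambda)$. Then \eqref{LY} gives $\|\cL_\beta^{n_1+n_2}\phi\|_*\le\lambda^{-1/5}$. Iterating this proves the second estimate.
\end{proof}

Fix an integer $n$. We consider two kinds of \emph{source}. Each consists of a set $\Sigma$ with stabilizer $S\subset\Gamma$, a scalar wave $F$, and a union of pieces $B$.
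\begin{itemize}
\item For a \emph{point source}, $\Sigma$ is a point of $Y_+$ and $B=B_n$. The wave $F$ is the transform $\cP f$, based at $\Sigma$, of a trigonometric polynomial of degree at most $\lambda^3$ with $\|f\|=1$.
\item For a \emph{line source on the side $\pm$}, $\Sigma=a_0$, and $B$ consists of the pieces on that side of $a_0$ which are separated from $Y_\pm$ by at most $n$ walls. The wave is $F=\sum F_\nu\Phi_\nu$, where $\sum|F_\nu|^2=1$ and the sum is over low indices with a common multiplier.
\end{itemize}
For $0\le j\le n$, let $\cS_j$ be the set of outer walls of those pieces of $B$ which are $j$ walls away from the initial piece. The boundary of $B$ consists of $\cS_n$, together with $a_0$ in the case of a line source.

Let $\varrho=d(z,\Sigma)$. Let $\theta$ be the polar angle for a point source, and the coordinate $t$ for a line source. Then $|F|\le\lambda^Ce^{-\varrho/2}$ on $\HH$ and
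\begin{equation}\label{far}
 F=\sum_\pm h_\pm(\theta)e^{-(1/2\pm i\lambda)\varrho}+O(\lambda^Ce^{-3\varrho/2}),\qquad\|h_\pm\|_{C^1}\le\lambda^C,
\end{equation}
where for a line source we stay on the chosen side. This follows from part (1) of Lemma \ref{modes} for line sources, and in the same way from the radial equation for point sources. Write $\|h_\pm\|^2$ for the integral of $|h_\pm|^2$ over a period, $2\pi$ or $\ell$.

The radial part of $\cP e^{ik\theta}$ is a multiple of a real function. Its coefficient of $e^{-(1/2-i\lambda)\varrho}$ is $c_\lambda\mathbf c(\lambda)$ for every $k$, where the Harish-Chandra function satisfies $|\mathbf c(\lambda)|^{-2}=\pi\lambda\tanh\pi\lambda$. Hence
\begin{equation}\label{point flux}
 \|h_+\|^2=\|h_-\|^2=1/\pi\qquad\text{for a point source.}
\end{equation}
For a line source on the side $\pm$, letting $r\to\pm\infty$ in \eqref{flux} shows that
\begin{equation}\label{line flux}
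 \text{the flux of }(F_\nu\overline{F_{\nu'}})\text{ is }\pm\tfrac\lambda2\big(\|h_-\|^2-\|h_+\|^2\big).
\end{equation}

To each source we attach the kernels
\[
 K^\pm(z,z')=\sum_{\substack{\alpha\in S\backslash\Gamma\\ \alpha Y_\pm\subset B}}F(\alpha z)\overline{F(\alpha z')},
\]
where for a line source the identity coset is left out.

\begin{lemma}\label{forget}
Let $n\ge C\log\lambda$. There are kernels $K_+^\infty$ and $K_-^\infty$, independent of $n$ and of the source, such that for $z,z'\in Z$,
\begin{align}
 |K^\pm(z,z')|&\le n\lambda^Ce^{-|t-t'|/4},\label{K size}\\
 K^+-K^-&=\|h_+\|^2K_+^\infty+\|h_-\|^2K_-^\infty+O\big(\lambda^Ce^{-cn}e^{-|t-t'|/4}\big).\label{K limit}
\end{align}
\end{lemma}

\begin{proof}
Let $d_a=d(a,\Sigma)$. A wall $a\in\cS_j$ has $d_a\ge jd_0$. It cuts off an interval of values of $\theta$, of length $4\arctan e^{-d_a}$ for a point source and $4\operatorname{artanh}e^{-d_a}$ for a line source. Modulo $S$, these intervals tile a period up to measure zero. So if $\theta_a$ is the midpoint,
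\begin{equation}\label{shadows}
 \sum_{a\in S\backslash\cS_j}e^{-d_a}\le C,\qquad\sum_{a\in S\backslash\cS_j}|h_\pm(\theta_a)|^2e^{-d_a}=\tfrac14\|h_\pm\|^2+O(\lambda^Ce^{-cj}).
\end{equation}
If $\alpha a_0=a$ and $z\in Z$, then $\varrho(\alpha z)\ge d_a+|t-t_\alpha|-C\log\lambda$, where $t_\alpha$ marks the point of $a$ nearest to $\Sigma$. Summing over the coset $\alpha\langle\tau\rangle$ gives
\begin{equation}\label{one wall}
 \sum_{\alpha a_0=a}e^{-\varrho(\alpha z)/2-\varrho(\alpha z')/2}\le\lambda^Ce^{-d_a}e^{-|t-t'|/4}.
\end{equation}
Every term of $K^\pm$ has $\alpha a_0\in\cS_j$ for some $j\le n$, and \eqref{K size} follows.

In $K^+-K^-$, only the terms with $\alpha a_0\in\cS_n$ survive. The sign of such a term is positive exactly when $\alpha Y_+$ is on the side of the source. Let $m=\lfloor n/2\rfloor$, and group the terms according to the wall $a=\alpha_aa_0$ in $\cS_m$ beyond which $\alpha a_0$ lies.

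Fix $a$, and use a half-plane coordinate $\zeta$ in which the perpendicular from $\Sigma$ to $a$ runs from $i$ to $ie^{-d_a}$. The points $\alpha z$ and $\alpha z'$ in this group have $|\zeta|\le\lambda^3e^{-d_a}$. There $e^{-\varrho}=(1+O(|\zeta|^2))\Im\zeta$ and $\theta=\theta_a+O(|\zeta|)$. Moreover $\Im\zeta=e^{-d_a}y_{\xi_a}\circ\alpha_a^{-1}$, where $\alpha_a\xi_a$ is the point $\zeta=\infty$. So at these points \eqref{far} becomes
\[
 F=\sum_\pm h_\pm(\theta_a)\big(e^{-d_a}y_{\xi_a}\circ\alpha_a^{-1}\big)^{1/2\pm i\lambda}+O(\lambda^Ce^{-cn}e^{-\varrho/2}).
\]
By \eqref{shadows} and \eqref{one wall}, the total effect of the error is acceptable in \eqref{K limit}.

For $\sigma,\sigma'\in\{\pm1\}$, define a function on $\T$ by
\[
 \phi_{\sigma\sigma'}(\xi)=\sgn(\xi)\sum_{j\in\Z}y_\xi(\tau^jz)^{1/2+i\sigma\lambda}\,y_\xi(\tau^jz')^{1/2-i\sigma'\lambda}.
\]
On $Z$ we have $y_\xi\le\lambda^Ce^{-|t-s|}$ and $|\partial_s\log y_\xi|\le\lambda^C$. So $\|\phi_{\sigma\sigma'}\|_{\mathrm{Lip}}\le\lambda^Ce^{-|t-t'|/4}$. The terms in the group of $a$ are $\alpha=\alpha_a\alpha'$ with $\alpha'a_0\in\cA_{n-m}(\xi_a)$, and the sign of such a term is $\sgn(\alpha'^{-1}\xi_a)$. By \eqref{cocycle}, the main terms add up to
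\[
 \sum_{a\in S\backslash\cS_m}\ \sum_{\sigma,\sigma'}h_\sigma(\theta_a)\overline{h_{\sigma'}(\theta_a)}\,e^{-(1+i(\sigma-\sigma')\lambda)d_a}\,\big(\cL_{(\sigma-\sigma')\lambda}^{n-m}\phi_{\sigma\sigma'}\big)(\xi_a).
\]
Lemma \ref{mixing} and \eqref{shadows} now give \eqref{K limit}, with $K_\pm^\infty=\frac14\langle\phi_{\pm\pm}\rangle$.
\end{proof}

\section{Proof of Proposition \ref{low}}\label{last}

Both $n$ and $R$ will be large multiples of $\log\lambda$. Until they are chosen, the constants $C$ and $c$ do not depend on these multiples. We write
\[
 \delta=\lambda^C\big(e^{-cn}+C^ne^{-R/4}\big),
\]
and for a piecewise wave $u$ we set
\[
 \partial u(z,z')=\langle u^+(z),u^+(z')\rangle-\langle u^-(z),u^-(z')\rangle.
\]
This kernel is additive under direct sums. The matrix of its low coefficients with respect to the products $\Phi_\nu(z)\overline{\Phi_{\nu'}(z')}$ is $\bG u^+-\bG u^-$.

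Any $\Gamma'_Y$-invariant wave $G$ on $\HH$ gives a piecewise wave $[G,Y]$, whose component on a piece $Y_1$ is
\[
 \sum_{\substack{\alpha\in\Gamma_Y'\backslash\Gamma\\ \alpha Y_1=Y}}G(\alpha z)\otimes\mathbf e_{\alpha^{-1}}.
\]
Here the $\mathbf e_\alpha$ are the standard basis of the left regular representation of $Q$. The sum is finite and its terms are orthogonal. For a source, we define
\[
 u_F=\bigoplus_YN_Y^{-1/2}[F_Y,Y],\qquad F_Y=\sum_{\beta\in(S\cap\Gamma_Y')\backslash\Gamma_Y'}F\circ\beta,
\]
where $Y$ runs over representatives modulo $S$ of the pieces of $B$, and $N_Y$ is the index of $S\cap\Gamma'_Y$ in $S\cap\Gamma_Y$. For line sources with a given side and multiplier, this extends to a linear map $F\mapsto u_F$.

\begin{lemma}\label{periodize}
The sums defining $u_F$ converge locally uniformly, and for $z,z'\in Z$,
\[
 \langle u_F^\pm(z),u_F^\pm(z')\rangle=\iota^\pm F(z)\overline{F(z')}+\sum_{j\in\Z}K^\pm(z,\tau^{jL}z')+O(\delta).
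\]
Here $\iota^\pm=1$ for a line source on the side $\pm$, and $\iota^\pm=0$ otherwise.
\end{lemma}

\begin{proof}
Unfolding the first factor, the left side is
\begin{equation}\label{unfolded}
 \sum_{\substack{\alpha\in S\backslash\Gamma\\ \alpha Y_\pm\subset B}}\ \sum_{\beta\in(\alpha^{-1}S\alpha\cap\Gamma_\pm')\backslash\Gamma'_\pm}F(\alpha z)\overline{F(\alpha\beta z')}.
\end{equation}
Distinct terms give distinct pairs $\Sigma_1=\alpha^{-1}\Sigma$, $\Sigma_2=\beta^{-1}\Sigma_1$ of translates of $\Sigma$ lying in $B_{n+1}$. A term is at most $\lambda^Ce^{-d(z,\Sigma_1)/2-d(z',\Sigma_2)/2}$. So Lemma \ref{thin} gives absolute convergence. It also shows that the terms in which $\Sigma_1$ or $\Sigma_2$ is farther than $R$ from $a_0$ have absolute sum $O(\lambda^CC^ne^{-R/4})$.

If both are within $R$ of $a_0$, then $\Sigma_2\in\langle\tau^L\rangle\Sigma_1$. For walls this is Lemma \ref{quotient}. For points, $\beta^{-1}a_0$ is within $2R$ of $a_0$, so that lemma gives $\beta\in\langle\tau^L\rangle$. Finally, the terms with $\Sigma_2\in\langle\tau^L\rangle\Sigma_1$ are exactly the main terms in the statement.
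\end{proof}

Put $H_\pm(z,z')=\sum_jK_\pm^\infty(z,\tau^{jL}z')$ and $H=H_++H_-$. By Lemmas \ref{forget} and \ref{periodize} and by \eqref{point flux}, on $Z\times Z$ we have
\begin{equation}\label{point defect}
 \partial u_F=\pi^{-1}H+O(\delta)\qquad\text{for every point source.}
\end{equation}
To cancel this we need a piecewise wave $u$ of moderate mass for which $\partial u$ is a negative multiple of $H$. We get it by subtracting an average of point sources from a multiple of $E$. The next lemma shows that a logarithmic multiple is enough to keep the difference positive.

\begin{lemma}\label{positive}
Let $\Gamma''$ be $\Gamma'_+$ or the trivial group. The kernel $\sum_{\beta\in\Gamma''}E(z,\beta z')$ is positive semidefinite. If $n\ge\log\lambda$, it defines an operator of norm at most $C_2n$ on $L^2(\Gamma''\backslash B_n)$.
\end{lemma}

\begin{proof}
For even $g\in C_0^\infty(\R)$, the operator $\int g(s)\cos(s\sqrt{-\Delta-1/4})\,ds$ on $\HH$ has the kernel
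\[
 k_g(d)=-\frac1{\sqrt2\pi}\int_d^\infty\frac{g'(s)\,ds}{\sqrt{\cosh s-\cosh d}}.
\]
Summing over $\Gamma''$ gives the kernel of the same operator on $\Gamma''\backslash\HH$. Since $-\Delta\ge1/4$ there, the operator has norm at most $\|g\|_{L^1}$, and it is nonnegative if $\hat g\ge0$. By Mehler's formula, $E=k_g$ with $g(s)=\pi^{-1}\cos\lambda s$. Multiply this $g$ by $\chi(s/T)$, where $\chi\in C_0^\infty(\R)$ is even, $\chi(0)=1$ and $\hat\chi\ge0$, and let $T\to\infty$. Dominated convergence and Lemma \ref{thin} give positivity.

For the norm, take instead $\chi=1$ on $[-1,1]$. The part $\chi(s/T)g(s)$ gives an operator of norm $O(T)$. The rest of $E$ is $O(\lambda e^{-\max(d,T)/2})$. By Schur's test and Lemma \ref{thin}, it gives an operator of norm $O(\lambda e^{-T/4}C^n)$ on $L^2(\Gamma''\backslash B_n)$. Take $T$ to be a large multiple of $n$.
\end{proof}

By the lemma, $\sum_{\beta\in\Gamma_+'}E(z,\beta z')=\langle G(z),G(z')\rangle$ for some $\Gamma_+'$-invariant wave $G$ with values in a Hilbert space, and the operator
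\[
 J=\int_{\Gamma_+'\backslash B_n}\langle\,\cdot\,,G(x)\rangle G(x)\,dx
\]
satisfies $0\le J\le C_2n$. With $N=[\Gamma_+:\Gamma_+']$, define
\[
 u_1=N^{-1/2}[G,Y_+]\qquad\text{and}\qquad u_2=N^{-1/2}[(C_2n-J)^{1/2}G,Y_+].
\]
By Lemma \ref{quotient}, the elements of $\Gamma'$ outside $\langle\tau^L\rangle$ move $a_0$ by more than $2R$. So Lemma \ref{thin}, \eqref{E modes}, and Poisson summation give, for $z,z'\in Z$,
\begin{equation}\label{u1}
 \langle u_1^\pm(z),u_1^\pm(z')\rangle=\sum_{\beta\in\Gamma_\pm'}E(z,\beta z')=\frac1{\pi L\ell}\sum_\nu\Phi_\nu(z)\overline{\Phi_\nu(z')}+O(\delta).
\end{equation}
In particular $\partial u_1=O(\delta)$. We also have $|u_1^\pm|\le\lambda^C$ on $Z$ and $|u_1^+|^2\le C\lambda$ on $\mathcal F$.

For $x\in\mathcal F$, the wave $F_x=c_\lambda^{-1}E(\cdot,x)$ is a point source, with $f=1$. The set $B_n$ is tiled by the $\alpha^{-1}\mathcal F$ with $\alpha Y_+\subset B_n$. Unfolding the integral defining $J$ and comparing with \eqref{unfolded}, we find
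\[
 \langle u_2^+(z),u_2^+(z')\rangle=C_2n\langle u_1^+(z),u_1^+(z')\rangle-c_\lambda^2\int_{\mathcal F}\langle u_{F_x}^+(z),u_{F_x}^+(z')\rangle\,dx.
\]
By \eqref{equivariance}, the same identity holds for the components on every piece, and so on $Y_-$. Hence by \eqref{point defect},
\begin{equation}\label{u2}
 \partial u_2=-\pi^{-1}c_\lambda^2|M|\,H+O(\delta)\qquad\text{and}\qquad|u_2^\pm|^2\le C_2n|u_1^\pm|^2.
\end{equation}

Next let $D\in\cD$ with $\|D\|\le1$. Write $D=D^+-D^-$ as the difference of its positive and negative parts. For $\nu'\in\cJ$, the wave $F_{\nu'}^\pm=\sum_\nu(\sqrt{D^\pm})_{\nu\nu'}\Phi_\nu$ involves a single multiplier. We regard it as a multiple of a line source on the side $\pm$. Let $v_D$ be the direct sum of the $2|\cJ|$ resulting piecewise waves. It depends continuously on $D$.

Since $D$ has flux zero, \eqref{line flux} shows that the sum of the $\|h_+\|^2$ over these sources equals the sum of the $\|h_-\|^2$. Call the common value $m(D)$. It is continuous and nonnegative. Lemmas \ref{forget} and \ref{periodize} give
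\begin{equation}\label{vD}
 \partial v_D(z,z')=\sum_{\nu,\nu'}D_{\nu\nu'}\Phi_\nu(z)\overline{\Phi_{\nu'}(z')}+m(D)H+O(\delta).
\end{equation}
By \eqref{far} and \eqref{K size}, there is a constant $C_1$ such that, provided $\delta\le1$,
\[
 m(D)\le\lambda^{C_1}\|D\|\qquad\text{and}\qquad|v_D^\pm|^2\le n\lambda^{C_1}\|D\|\quad\text{on }Z.
\]
Set $\epsilon=\lambda^{-C_1}$. With $F=\cP f$ the point source at $o$, define for $\|D\|\le\epsilon$
\[
 u_D=u_F\oplus v_D\oplus\lambda^{-1/2}u_1\oplus\Big(\frac{1+\pi m(D)}{c_\lambda^2|M|}\Big)^{1/2}u_2.
\]
Choosing first $n$ and then $R$ to be large enough multiples of $\log\lambda$, we make $\delta$ and $e^{-L\ell/4}$ smaller than any prescribed power of $1/\lambda$. We now check the four claims.

(1) By \eqref{point defect}, \eqref{u2}, and \eqref{vD}, the multiples of $H$ in $\partial u_D$ cancel. What is left is $\sum D_{\nu\nu'}\Phi_\nu\overline{\Phi_{\nu'}}+O(\delta)$. Applying part (2) of Lemma \ref{modes} in each variable, we get
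\[
 \|\bG u_D^+-\bG u_D^--D\|\le\lambda^C\delta\le\epsilon/2.
\]

(2) In the same way \eqref{u1} gives $\bG u_1^\pm\ge(\pi L\ell)^{-1}-\lambda^C\delta\ge\lambda^{-1}$, and $\bG u_D^\pm\ge\lambda^{-1}\bG u_1^\pm$.

(3) Each summand is $O(\lambda^C)$ on $Z$. Since $c_\lambda^2\asymp\lambda$, the last three summands have mass $O(n)$ on $\mathcal F$. For the first, Lemma \ref{periodize} and \eqref{K size} show that
\begin{equation}\label{local kernel}
 \langle u_F^+(z),u_F^+(z')\rangle=K^+(z,z')+O(\lambda^{-3})\qquad\text{for }z,z'\in\Omega\cup\mathcal F.
\end{equation}
Moreover $\int_{\mathcal F}K^+(z,z)\,dz=\int_{B_n}|\cP f|^2$. This is at most $C_2n$, by Lemma \ref{positive} for the trivial group, because $E$ is the kernel of $\cP\cP^*$.

(4) By \eqref{local kernel},
\[
 \Big|\int u_D^+\,d\mu\Big|^2\ge\Big|\int u_F^+\,d\mu\Big|^2=\sum_{\alpha Y_+\subset B_n}\Big|\int\cP f(\alpha z)\,d\mu(z)\Big|^2+O(\lambda^{-3}\|\mu\|^2).
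\]
Walls are at least $d_0$ apart, so the sum includes every $\alpha$ with $d(o,\alpha o)\le\log\lambda$.

It remains to reduce the dimension. All the $u_D$ lie in a space of piecewise waves of dimension at most $3+2|\cJ|^2$. The low coefficients of the elements of this space, on both sides of $a_0$, generate a $Q$-invariant subspace $V$ of dimension at most
\[
 2|\cJ|(3+2|\cJ|^2)|Q|\le\lambda^C.
\]
Replace $u_D$ by its orthogonal projection to $V$. This changes no low coefficient and increases no norm, so (1), (2), and (3) persist. By part (5) of Lemma \ref{modes}, it changes $u_D^+$ by at most $e^{-\lambda/2}$ on $\Omega$, so (4) persists as well. This proves Proposition \ref{low}. \qed

\end{document}
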